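\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\cP{\mathcal P}
\def\cE{\mathcal E}
\def\cA{\mathcal A}
\def\B{\mathsf B}
\def\1{\mathbf 1}
\def\ve{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Capa}{Cap}

\title{The minimal spanning arborescence above dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the wired minimal spanning arborescence with independent exponential weights. On $\Z^d$ with $d\ge5$ we prove that it has infinitely many components, that each component has one end, and that the component of the origin has on average of order $r^4$ vertices in a box of radius $r$. We also prove that the path from the origin to infinity converges to Brownian motion under diffusive scaling, as does the loop contracting random walk. The statements on components and ends hold on every transitive graph whose wired uniform spanning forest is disconnected.

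The proofs rest on an exact representation. Conditionally on the sets contracted by the Chu--Liu--Edmonds--Bock algorithm, the arborescence induces the uniform spanning forest of the contracted graph.
\end{abstract}

\section{Introduction}

Give a random weight to each orientation of each edge of a graph. Among the spanning trees directed towards a fixed root, the one of least total weight is the \textbf{minimal spanning arborescence (MSA)}. It is a classical object of combinatorial optimization, computed by the algorithm of Chu and Liu \cite{CL}, Edmonds \cite{Ed} and Bock \cite{Bo}, which we call the CLEB algorithm.

Ray and Sen \cite{RS} asked whether the MSA has an infinite volume limit, and what the geometry of that limit is. They constructed the limit on a class of transient trees. They also showed that on nonamenable unimodular graphs it has infinitely many components, all one-ended, provided that a self-interacting process called the loop contracting random walk is transient. Later work concerns the complete graph: Bagchi and Ray \cite{BR} identified the local limit, and Bagchi, de la Fuente and Krishnan \cite{BFK} proved a central limit theorem for the total weight. None of these results covers a Euclidean lattice of dimension two or more.

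For the two standard undirected models, the basic question on $\Z^d$ is the number of trees. Pemantle \cite{Pe} proved that the uniform spanning forest is disconnected exactly when $d\ge5$. In those dimensions its trees are one-ended and four-dimensional \cite{BLPS}, and its branches scale to Brownian motion \cite{La}. For the minimal spanning forest \cite{LPS} the question is much harder, and disconnectedness in high dimensions was obtained only very recently \cite{MSF}. In this article we show that, although it is defined by minimization, the MSA has all these properties of the uniform spanning forest in every dimension $d\ge5$.

\subsection{Definitions and main results}

Let $G=(V,E)$ be an infinite, connected, locally finite graph without loops. Each edge has two orientations, and an oriented edge $e$ goes from its tail $e_-$ to its head $e_+$. Throughout, the oriented edges carry i.i.d.\ Exponential$(1)$ weights $U_e$.

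For finite $\Lambda\subset V$, let $T_\Lambda$ be the choice of one outgoing edge at each vertex of $\Lambda$ that has least total weight among the choices without cycles. The \textbf{wired MSA} is the almost sure limit $T$ of $T_\Lambda$ as $\Lambda\uparrow V$, when this limit exists. The \textbf{future} of a vertex is the directed path that starts from it. We write $T(x)$ for the vertex set of the component of $x$. A tree is \textbf{one-ended} if it has exactly one infinite simple path from each vertex.

The \textbf{loop contracting random walk (LCRW)} of \cite{RS} moves as a simple random walk, except that each cycle it closes is contracted to a single vertex, from which the walk continues. Let $\B_r=[-r,r]^d\cap\Z^d$.

\begin{thm}\label{thm:lattice}
Let $d\ge5$. The wired MSA on $\Z^d$ exists and has the following properties.
\begin{enumerate}[(a)]
\item Almost surely it has infinitely many components, and each of them is one-ended.
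\item There are constants $c,C>0$ such that $cr^4\le\E|T(0)\cap\B_r|\le Cr^4$ for all $r\ge1$.
\item Let $\Gamma_0,\Gamma_1,\dots$ be the vertices on the future of $0$. There is $\sigma\in(0,\infty)$ such that $(n^{-1/2}\Gamma_{\lfloor nt\rfloor})_{t\ge0}$ converges in law, locally uniformly in $t$, to $\sigma$ times a standard Brownian motion in $\mathbb R^d$. The same holds, with another constant, if $\Gamma_0,\Gamma_1,\dots$ are the tails of the successive edges crossed by the LCRW from $0$.
\end{enumerate}
\end{thm}

Part (a) needs no symmetry. Let $\partial A$ be the set of oriented edges with tail in $A$ and head outside $A$. We say that $G$ satisfies $(\mathrm I_D)$ if its degrees are bounded and $|\partial A|\ge c|A|^{1-1/D}$ for some $c>0$ and all finite $A\subset V$. For instance, $\Z^d$ satisfies $(\mathrm I_d)$.

\begin{thm}\label{thm:general}
If $G$ satisfies $(\mathrm I_D)$ with $D>2$, then the wired MSA exists and all its components are one-ended almost surely. If $D>4$, then it has infinitely many components almost surely, and
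\[
\E|T(o)\cap K|\le C|K|^{4/D}\qquad\text{for all $o\in V$ and all finite $K\subset V$.}
\]
\end{thm}

\begin{corollary}\label{cor:transitive}
On a transient vertex-transitive graph, every component of the wired MSA is one-ended almost surely. If the wired uniform spanning forest of the graph is disconnected, then the wired MSA has infinitely many components almost surely.
\end{corollary}

All these results come from one structural fact. The CLEB algorithm contracts cycles repeatedly. We call a set of vertices that it turns into a single vertex a \textbf{cluster}, and we call the record of the contractions that formed the cluster its \textbf{history}. Precise definitions are in Section~\ref{sec:clusters}.

\begin{thm}\label{thm:usf}
Suppose $G$ satisfies $(\mathrm I_D)$ with $D>2$. Almost surely the maximal clusters form a partition $\cP$ of $V$ into finite connected sets. Conditionally on $\cP$ and on the histories of its blocks, the edges of $T$ that join different blocks form the wired uniform spanning forest of the quotient graph $G/\cP$.
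\end{thm}

We do not determine the number of components on $\Z^3$ or $\Z^4$, and our method is specific to exponential weights; see Section~\ref{sec:open}.

\subsection{Main techniques and perspectives}

The LCRW is not Markovian on $G$, and the MSA is not a uniform spanning tree, even on a triangle \cite{BR}. Theorem~\ref{thm:usf} shows that both difficulties are confined to the law of $\cP$. Given $\cP$, the branches are loop erased random walks on $G/\cP$. We know little about this graph at first. However, a function on $G/\cP$ is a function on $G$ with the same energy, so the Sobolev and Nash inequalities of $G$ hold for every partition. Together with the fact that two LCRWs are independent until they meet, this gives Theorem~\ref{thm:general}.

The scaling limit needs more, because a cluster is a short circuit and large clusters could make the walk superdiffusive. We must show that the diameter of a cluster has a finite second moment, although clusters are built from loops of a walk that is itself sped up by clusters. There are two steps.

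First, we add a killing rate to the representation and continue it analytically to negative values. This gives exponential moments for the number of vertices that the LCRW visits in a set, with no Markov property needed. It follows that clusters are thin, and hence that few successive loops are attached to the cluster of the origin.

Second, a loop must travel far and also come back. For $d\ge5$, coming back costs a further power of the distance. So any polynomial tail bound on the diameter improves itself until its exponent exceeds $2$.

The memoryless property of the CLEB algorithm is taken from \cite{RS}; it also underlies the computation of the law of a run of the algorithm in \cite{Gumbel}. Halberstam and Hutchcroft \cite{HH} studied a different model, the arboreal gas, by viewing it as a uniform spanning forest of a random graph. We also use Wilson's algorithm \cite{Wi}, an argument of Khas'minskii \cite{Kh}, the forward--backward martingales of Lyons and Zheng \cite{LZ}, and Lawler's method for loop erased walk in high dimensions \cite{La}. For standard facts on electrical networks and spanning trees we refer to \cite{LP}.

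\paragraph{Organization:} Section~\ref{sec:clusters} proves the representation in finite volume and derives three estimates from it. Section~\ref{sec:infinite} proves Theorems~\ref{thm:general} and~\ref{thm:usf}. Section~\ref{sec:diam} bounds the diameter of clusters in $\Z^d$, and Section~\ref{sec:scaling} completes the proof of Theorem~\ref{thm:lattice}. Section~\ref{sec:open} lists open questions.

\section*{Summary of notations}
\begin{itemize}
\item $\cE(f)=\sum_{xy\in E}(f(x)-f(y))^2$, and $\cE(f,f')$ is the associated bilinear form.
\item $\Capa(A)$ is the effective conductance from $A$ to infinity in $G$.
\item $\pi(x)$ is the block of the partition $\pi$ that contains $x$.
\item $\cP_\Lambda$ is the set of maximal clusters in $\Lambda$, and $F_\Lambda$ is the set of their exit edges.
\item $R_\Lambda(x)$ is the set of vertices visited by the LCRW from $x$ before it leaves $\Lambda$.
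\item Distances and diameters in $\Z^d$ are in the supremum norm.
\item The positive constants $c,C$ depend only on $G$ and $D$ and may change from line to line.
\end{itemize}

\section{Clusters of the CLEB algorithm}\label{sec:clusters}

In this section $G$ is arbitrary and $\Lambda\subset V$ is finite.

\subsection{Clusters and the LCRW}

The contraction phase of the CLEB algorithm acts on a partition of $\Lambda$, starting from the singletons. When a block $A$ appears, set
\[
y_A=\min_{e\in\partial A}\Big(U_e-\sum_{B}y_B\Big),
\]
where the sum is over the earlier blocks $B$ that contain $e_-$. The minimizing edge $e(A)$ is the \textbf{exit edge} of $A$. Whenever the exit edges of some current blocks form a cycle, replace these blocks by their union.

Let $\cP_\Lambda$ be the final partition and let $F_\Lambda=\{e(A):A\in\cP_\Lambda\}$. The \textbf{history} of a block $A$ is the list of blocks strictly contained in $A$, with their exit edges. The theorem of Chu, Liu, Edmonds and Bock (see \cite[Section 3.1]{RS}) says the following. The arborescence $T_\Lambda$ consists of $F_\Lambda$ and, for each $A\in\cP_\Lambda$, a spanning tree of $A$ directed towards the tail of $e(A)$. This tree is determined by $e(A)$ and the history of $A$.

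Two different cycles involve disjoint sets of blocks, and merging one does not affect the other. So merges commute, and the blocks created and their exit edges do not depend on the order of the merges; compare \cite[Lemma 3.1]{RS}. Call a finite set $A$ a \textbf{cluster} if $\cP_A=\{A\}$. We record three properties.

\begin{enumerate}[(C1)]
\item The blocks created in $\Lambda$ are exactly the clusters contained in $\Lambda$. In particular clusters are connected, and any two are nested or disjoint.
\item The event that $A$ is a cluster, its history and its exit edge depend only on the weights of edges with tail in $A$.
\item Given that $A$ is a cluster and given its history, $e(A)$ is uniform on $\partial A$.
\end{enumerate}

For (C1), perform the merges inside a given set first. Property (C2) is clear. For (C3), recall that if we reveal the minimum of i.i.d.\ Exponential$(1)$ variables and its location, and subtract the minimum from the others, then these are again i.i.d.\ Exponential$(1)$. No edge of $\partial A$ is revealed before $A$ is formed, so the quantities minimized in the definition of $y_A$ are conditionally i.i.d.\ (see \cite[Lemma 3.9]{RS}).

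One possible order of merges is to follow the exit edges from a vertex $x$, merging each cycle as soon as it is closed. By (C3) this process is the LCRW. Once it leaves $\Lambda$, the blocks on its path can never lie on a cycle. Hence $R_\Lambda(x)$ is the union of the blocks on the path from $\cP_\Lambda(x)$ to $\Lambda^c$ in $F_\Lambda$. The walk takes exactly one step out of each cluster contained in $R_\Lambda(x)$. We set $R_\Lambda(x)=\emptyset$ for $x\notin\Lambda$.

For $A\subset\Lambda$, write $x\to A$ if $R_\Lambda(x)$ meets $A$. For $x\in\Lambda\setminus A$, this is the event that the path from $x$ in $F_{\Lambda\setminus A}$ ends with an edge into $A$. It does not depend on the weights of edges with tail in $A$.

\subsection{A uniform spanning tree}

For a partition $\pi$ of $\Lambda$, let $\Lambda/\pi$ be the graph obtained by collapsing each block to a vertex, collapsing $\Lambda^c$ to a root, and deleting loops. Let $\tau(\pi)$ be its number of spanning trees, and put
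\[
w(A)=\frac{\P(A\text{ is a cluster})}{|\partial A|},\qquad w(\pi)=\prod_{A\in\pi}w(A).
\]

\begin{proposition}\label{prop:ust}
We have $\P(\cP_\Lambda=\pi)=w(\pi)\tau(\pi)$. Given $\cP_\Lambda=\pi$ and the histories of its blocks, $F_\Lambda$ is a uniform spanning tree of $\Lambda/\pi$, directed towards the root.
\end{proposition}

\begin{proof}
Fix a history $h_A$ and an edge $f_A\in\partial A$ for each $A\in\pi$, such that the edges $f_A$ form no cycle in $\Lambda/\pi$. The algorithm ends with the partition $\pi$, these histories and these exit edges if and only if each $A\in\pi$ is a cluster with history $h_A$ and exit edge $f_A$. By (C2) and (C3), this has probability
\[
\prod_{A\in\pi}\frac{\P(A\text{ is a cluster with history }h_A)}{|\partial A|},
\]
which does not depend on $(f_A)$. Since every edge has both orientations, the choices of $(f_A)$ are in bijection with the spanning trees of $\Lambda/\pi$.
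\end{proof}

By Wilson's algorithm \cite{Wi}, the path from $\pi(x)$ in $F_\Lambda$ is therefore, conditionally, the loop erasure of a simple random walk on $\Lambda/\pi$.

Call a function on $V$ \textbf{$\pi$-admissible} if it is constant on each block of $\pi$ and vanishes off $\Lambda$. The Green function $g_\pi(\cdot,y)$ is the admissible function with $\cE(g_\pi(\cdot,y),f)=f(y)$ for all admissible $f$. It is symmetric and nonnegative. The ratio $g_\pi(x,y)/g_\pi(y,y)$ is the probability that simple random walk on $\Lambda/\pi$ from $\pi(x)$ hits $\pi(y)$ before the root.

\begin{lemma}\label{lem:green}
Let $y\in\Lambda$, let $\pi'$ be a partition of $\Lambda\setminus\{y\}$, and let $\pi=\pi'\cup\{\{y\}\}$. Then
\begin{equation}\label{eq:density}
\P(\cP_{\Lambda\setminus\{y\}}=\pi')=\deg(y)\,g_\pi(y,y)\,\P(\cP_\Lambda=\pi).
\end{equation}
Consequently $\P(y\in R_\Lambda(x))\le\deg(y)\,\E\, g_{\cP_\Lambda}(x,y)$ for all $x\in\Lambda$.
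\end{lemma}

\begin{proof}
We have $w(\pi)=w(\pi')/\deg(y)$, and Kirchhoff's formula gives $g_\pi(y,y)=\tau(\pi')/\tau(\pi)$. So \eqref{eq:density} follows from Proposition~\ref{prop:ust}. Given $\cP_{\Lambda\setminus\{y\}}=\pi'$, the event $y\in R_\Lambda(x)$ has probability $g_\pi(x,y)/g_\pi(y,y)$ by Wilson's algorithm. Multiply by \eqref{eq:density} and sum over $\pi'$.
\end{proof}

For $A\subset\Lambda$, let $c_\Lambda(A)$ be the expected effective conductance between $A$ and $\Lambda^c$ after the blocks of $\cP_{\Lambda\setminus A}$ have been collapsed. The current can be measured at $A$ or at $\Lambda^c$. Using Wilson's algorithm and then Rayleigh monotonicity, we get
\begin{equation}\label{eq:cap}
c_\Lambda(A)=\sum_{e\in\partial A}\P(e_+\not\to A)=\sum_{e\in\partial\Lambda}\P(e_-\to A),\qquad c_\Lambda(A)\ge\Capa(A).
\end{equation}

\begin{lemma}\label{lem:cap}
For every $x\in V$ and every family $\cA$ of finite sets,
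\[
\P(\text{some cluster in $\cA$ contains $x$})\le\frac{\deg(x)}{\inf_{A\in\cA}\Capa(A)}.
\]
\end{lemma}

\begin{proof}
Let $E_A$ be the event that $A$ is the smallest cluster in $\cA$ containing $x$. These events are disjoint. By (C2), $E_A$ is independent of $\{z\to A\}$. If both occur, then $A\subset R_\Lambda(z)$, because $A$ lies in a single block of $\cP_\Lambda$. Therefore
\[
\sum_{A\subset\Lambda}\P(E_A)\,\P(z\to A)\le\P(z\to\{x\}).
\]
Sum over the tails $z$ of the edges of $\partial\Lambda$. By \eqref{eq:cap},
\[
\sum_{A\subset\Lambda}\P(E_A)\Capa(A)\le c_\Lambda(\{x\})\le\deg(x).
\]
Now let $\Lambda\uparrow V$.
\end{proof}

\subsection{Exponential moments}

The next lemma is Khas'minskii's bound for the LCRW. Its usual proof uses the Markov property, which we replace by an analytic continuation.

\begin{lemma}\label{lem:exp}
Let $K\subset\Lambda$ and $\ve>0$. Suppose that $\ve\sum_{y\in K}g_\pi(z,y)\le1/2$ for all $z\in\Lambda$ and all partitions $\pi$ of $\Lambda$. Then for every $x\in\Lambda$,
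\[
\E\prod_{y\in K\cap R_\Lambda(x)}\Big(1+\frac{\ve}{\deg(y)}\Big)\le2.
\]
\end{lemma}

\begin{proof}
Let $m:\Lambda\to(0,\infty)$ and write $m(A)=\sum_{y\in A}m(y)$. Add an edge from each $y\in\Lambda$ to the root, with an exponential weight of rate $m(y)$. The exit edge of a cluster is now chosen with probability proportional to its rate. So the proof of Proposition~\ref{prop:ust} applies, with the new edges given conductances $m(y)$.

By the matrix-tree theorem, the final partition equals $\pi$ with probability $w_m(\pi)\det\Delta^m_\pi$. Here $\Delta_\pi^m$ is the matrix of the form $\cE(f)+\sum_ym(y)f(y)^2$ in the basis $(\1_A)_{A\in\pi}$, and $w_m(\pi)$ is the product over $A\in\pi$ of
\[
w_m(A)=\frac1{|\partial A|+m(A)}\,\E\Big[\1_{\{A\text{ is a cluster}\}}\prod_{\text{clusters }B\subsetneq A}\frac{|\partial B|}{|\partial B|+m(B)}\Big].
\]
Expectations here and below refer to the original model. In particular,
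\begin{equation}\label{eq:norm}
\sum_\pi w_m(\pi)\det\Delta_\pi^m=1.
\end{equation}

Compute in two ways the probability that the LCRW from $x$ reaches the root through an original edge: step by step, and by Wilson's algorithm. This gives
\begin{equation}\label{eq:FK}
\E\prod_{\text{clusters }B\subset R_\Lambda(x)}\frac{|\partial B|}{|\partial B|+m(B)}=\sum_\pi w_m(\pi)\det\Delta_\pi^m\cdot h^m_\pi(x),
\end{equation}
where $h^m_\pi$ solves $h+\sum_yg_\pi(\cdot,y)m(y)h(y)=1$ on $\Lambda$. Both sides of \eqref{eq:norm} and \eqref{eq:FK} are rational functions of $m$. So the identities hold for every real $m$ at which all their terms are defined.

Take $m=-\ve\1_K$. The operator $f\mapsto\ve\sum_{y\in K}g_\pi(\cdot,y)f(y)$ has norm at most $1/2$ on $\ell^\infty(\Lambda)$. Hence $h^m_\pi$ is well defined and at most $2$. The eigenvalues of this operator are also at most $1/2$, which means that $\ve\sum_{y\in K}f(y)^2\le\cE(f)/2$ for all admissible $f$. So every $\Delta^m_\pi$ is positive definite. Taking $f=\1_B$ shows that $|\partial B|+m(B)>0$ for every nonempty $B\subset\Lambda$.

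Thus the terms of \eqref{eq:norm} are nonnegative, and the right side of \eqref{eq:FK} is at most $2$. On the left side every factor is at least $1$, and the factor of $B=\{y\}$ with $y\in K$ is at least $1+\ve/\deg(y)$.
\end{proof}

\section{Ends and number of components}\label{sec:infinite}

In this section $G$ satisfies $(\mathrm I_D)$ with $D>2$. This implies the Sobolev inequality
\begin{equation}\label{eq:sob}
\|f\|_{2D/(D-2)}^2\le C\,\cE(f)\qquad\text{for finitely supported $f$}
\end{equation}
(see \cite[Section 4]{Wo}). In particular $\Capa(A)\ge c|A|^{1-2/D}$.

\subsection{The infinite volume limit}

By Lemma~\ref{lem:cap},
\begin{equation}\label{eq:size}
\P(\text{some cluster with at least $s$ vertices contains $x$})\le Cs^{2/D-1}.
\end{equation}
So almost surely every vertex lies in a maximal cluster. Let $\cP$ be the partition into maximal clusters and let $F$ be the set of their exit edges.

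As soon as $\Lambda\supset\cP(x)$, the set $\cP(x)$ is a block of $\cP_\Lambda$, and the edge of $T_\Lambda$ leaving $x$ no longer depends on $\Lambda$. Hence the wired MSA $T$ exists. It is obtained from $F$ by replacing each block with a finite tree. The range $R(x)=\bigcup_\Lambda R_\Lambda(x)$ of the LCRW is the union of the blocks on the future of $\cP(x)$ in $F$.

\begin{proof}[Proof of Theorem~\ref{thm:usf}]
Fix finite sets $V_n\uparrow V$. The partitions $\cP_{V_n}$, their histories and the forests $F_{V_n}$ converge locally almost surely. By Proposition~\ref{prop:ust}, it is enough to show that for almost every $(\cP_{V_n})_{n\ge1}$, the uniform spanning tree of $V_n/\cP_{V_n}$ converges in law to the wired uniform spanning forest of $G/\cP$.

We work in the Hilbert space of square summable antisymmetric functions on oriented edges. Let $H_n$ be the space of gradients of $\cP_{V_n}$-admissible functions. Let $H$ be the closure of the space of gradients of finitely supported functions that are constant on the blocks of $\cP$. By the transfer current theorem \cite{BP,BLPS}, the tree and the forest are determinantal, with kernels the orthogonal projections onto $H_n$ and $H$. So fix a vector $\chi$, and let $\nabla f_n$ be its projection onto $H_n$. We must show that $\nabla f_n$ converges weakly to the projection of $\chi$ onto $H$.

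By \eqref{eq:sob}, the sequence $(f_n)$ is bounded in $\ell^{2D/(D-2)}$. Let $f$ be a pointwise limit along a subsequence. Then $\nabla f_n\to\nabla f$ weakly along this subsequence, and $f$ is constant on the blocks of $\cP$ and tends to $0$ at infinity. The functions $\mathrm{sgn}(f)(|f|-\ve)_+$ have finite support, and their gradients converge to $\nabla f$ as $\ve\to0$. Hence $\nabla f\in H$.

Finally, a finitely supported function that is constant on the blocks of $\cP$ is $\cP_{V_n}$-admissible for all large $n$. So $\chi-\nabla f$ is orthogonal to $H$, as required.
\end{proof}

\subsection{Intersections of ranges}

\begin{lemma}\label{lem:occupation}
For all finite $\Lambda$, all partitions $\pi$ of $\Lambda$, all $x\in\Lambda$ and all $K\subset\Lambda$,
\[
\sum_{y\in K}g_\pi(x,y)\le C|K|^{2/D}.
\]
\end{lemma}

\begin{proof}
Let $f=g_\pi(x,\cdot)$ and $s>0$. The function $f\wedge s$ is admissible, so
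\[
\cE(f\wedge s)\le\cE(f,f\wedge s)=f(x)\wedge s\le s.
\]
By \eqref{eq:sob}, $s^2|\{f\ge s\}|^{1-2/D}\le Cs$. Thus the $i$th largest value of $f$ is at most $Ci^{2/D-1}$. Sum over $i\le|K|$.
\end{proof}

Write $p(x,y)=\P(y\in R(x))$. Combine Lemma~\ref{lem:occupation} with Lemmas~\ref{lem:green} and~\ref{lem:exp}, and let $\Lambda\uparrow V$. For every finite nonempty $K$ and every $\lambda>0$ we get
\begin{gather}
\sum_{y\in K}p(x,y)\le C|K|^{2/D},\qquad\sum_{y\in K}p(y,x)\le C|K|^{2/D},\label{eq:p}\\
\P\big(|R(x)\cap K|\ge\lambda|K|^{2/D}\big)\le2e^{-c\lambda}.\label{eq:thin}
\end{gather}

\begin{lemma}\label{lem:indep}
Let $R'(x)$ be a copy of $R(x)$ that is independent of $R(o)$. Then
\[
\P(x\in T(o))=\P(R(o)\cap R'(x)\ne\emptyset).
\]
\end{lemma}

\begin{proof}
We have $x\in T(o)$ if and only if $R(o)$ and $R(x)$ meet. The event $\{R_\Lambda(o)=S\}$ depends only on the weights of edges with tail in $S$. Hence
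\[
\P(R_\Lambda(o)\cap R_\Lambda(x)=\emptyset)=\sum_{S\cap S'=\emptyset}\P(R_\Lambda(o)=S)\,\P(R_\Lambda(x)=S').
\]
Let $\Lambda\uparrow V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We use the following theorem of Lyons, Morris and Schramm \cite{LMS} (see also \cite[Theorem 2.1]{Hu}). Suppose that in an infinite, connected, locally finite graph, every finite set of vertices with total degree $t$ has at least $ct^{1-1/D}$ boundary edges, where $D>2$. Then all components of the wired uniform spanning forest are one-ended almost surely.

Passing from $G$ to $G/\cP$ preserves the boundary of a union of blocks and does not increase its total degree. So the theorem applies to $G/\cP$. By Theorem~\ref{thm:usf} the components of $F$ are one-ended, and therefore so are those of $T$.

Now let $D>4$, and put $\varphi(y)=\sum_{x\in K}p(x,y)$. By Lemma~\ref{lem:indep},
\[
\E|T(o)\cap K|\le\sum_yp(o,y)\varphi(y).
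\]
By \eqref{eq:p}, the $i$th largest value of $p(o,\cdot)$ is at most $Ci^{2/D-1}$, and the $i$th largest value of $\varphi$ is at most $C\min\{|K|^{2/D},|K|\,i^{2/D-1}\}$. The rearrangement inequality gives
\[
\E|T(o)\cap K|\le C|K|^{2/D}\sum_{i\le|K|}i^{2/D-1}+C|K|\sum_{i>|K|}i^{4/D-2}\le C|K|^{4/D}.
\]

Suppose that $T$ has at most $k$ components with probability $\delta>0$. On this event at least $|K|^2/k$ ordered pairs of vertices of $K$ lie in a common component. So $\delta|K|^2/k\le C|K|^{1+4/D}$, which is false for large $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transitive}]
In a transient transitive graph, balls of radius $r$ have at least $cr^3$ vertices \cite{Wo}. If the wired uniform spanning forest is disconnected, they have at least $cr^5$ vertices \cite[Section 9]{BLPS}. A transitive graph whose balls have at least $cr^D$ vertices satisfies $(\mathrm I_D)$; see \cite{CSC} and \cite[Section 7]{LMS}. Now apply Theorem~\ref{thm:general}.
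\end{proof}

\section{The diameter of a cluster}\label{sec:diam}

From now on $G=\Z^d$ with $d\ge5$, and $D=d$. This section proves the following.

\begin{proposition}\label{prop:diam}
For all $r\ge1$ we have $\P(\diam\cP(0)\ge r)\le Cr^{-2-1/12}$. Moreover $\E|\cP(0)|<\infty$.
\end{proposition}

The proof compares the tail of the diameter with the quantity
\[
\eta(\rho)=\E\min\Big\{1,\frac{(1+\diam\cP(0))^2}{\rho^2}\Big\},\qquad\rho\ge1.
\]
Note that $\eta(\rho)\ge\rho^{-2}$, and that $\eta(\rho/a)\le a^2\eta(\rho)$ for $1\le a\le\rho$.

\subsection{The walk on the quotient graph}

Let $\pi$ be a partition of $\Z^d$ into finite connected sets. Define a Markov chain $(Y_n)$ on $\Z^d$, each step of which has three parts:
\begin{itemize}
\item move to a uniform vertex of the current block;
\item take one step of lazy simple random walk, with holding probability $1/2$;
\item move to a uniform vertex of the block reached.
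\end{itemize}
The blocks $\pi(Y_n)$ perform a delayed simple random walk on $\Z^d/\pi$. The transition matrix is $Q=\Pi S\Pi$, where $\Pi$ averages over blocks and $S$ is the lazy walk. It is symmetric, and $0\le Q\le I$ as an operator on $\ell^2$. We write $W_n=\pi(Y_0)\cup\dots\cup\pi(Y_n)$, which is a connected set.

\begin{lemma}\label{lem:nash}
For every $\pi$, all $x,y$ and all $n\ge1$,
\[
Q^n(x,y)\le\min\{Cn^{-d/2},\,1/|\pi(x)|\}.
\]
\end{lemma}

\begin{proof}
The function $f_n=Q^n(\cdot,y)$ is constant on blocks and has sum $1$. This gives the second bound. Put $a_n=\|f_n\|_2^2$. By the Nash inequality $\|f\|_2^{2+4/d}\le C\cE(f)\|f\|_1^{4/d}$ on $\Z^d$,
\[
a_n-a_{n+1}\ge\langle f_n,(I-Q)f_n\rangle=\cE(f_n)/(4d)\ge c\,a_n^{1+2/d}.
\]
Hence $a_n\le Cn^{-d/2}$, uniformly in $y$. The first bound follows by the Cauchy--Schwarz inequality.
\end{proof}

Now take $\pi=\cP$. We write $\P_x$ for the joint law of the environment (the partition and the histories) and of the chain started at $x$. The environment is a translation equivariant function of the weights, and $Q$ is symmetric and irreducible. So the environment seen from $Y_n$ is a stationary, reversible and ergodic Markov chain. In particular each $\delta_n:=\diam\cP(Y_n)$ has the law of $\diam\cP(0)$. Also $\|Y_{n+1}-Y_n\|_\infty\le\delta_n+\delta_{n+1}+1$.

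\begin{lemma}\label{lem:exit}
For $n\ge0$ and $\rho\ge1$, we have $\P_x(\diam W_n\ge\rho)\le C(n+1)\eta(\rho)$.
\end{lemma}

\begin{proof}
We may assume $\rho\ge2$. The probability that $\delta_k\ge\rho/4$ for some $k\le n$ is at most $16(n+1)\eta(\rho)$. Put
\[
\xi_k=(Y_{k+1}-Y_k)\1_{\{\delta_k,\delta_{k+1}<\rho/4\}},
\]
so that $\E|\xi_k|^2\le C\rho^2\eta(\rho)$. Let $b(z)$ be the mean of $\xi_0$ given the environment, when $Y_0=z$. Then $M_j=\sum_{k<j}(\xi_k-b(Y_k))$ is a martingale. By reversibility, $M'_j=\sum_{n-j\le k<n}(-\xi_k-b(Y_{k+1}))$, $j\le n$, has the same law. For $j\le n$,
\[
2\sum_{k<j}\xi_k=M_j-(M'_n-M'_{n-j})+b(Y_0)-b(Y_j).
\]
Doob's inequality, together with $\E|b(Y_j)|^2\le\E|\xi_0|^2$, gives
\[
\E\max_{j\le n}\Big|\sum_{k<j}\xi_k\Big|^2\le C(n+1)\rho^2\eta(\rho).
\]
If all the $\delta_k$ and all these partial sums are smaller than $\rho/4$, then $\diam W_n<\rho$. Markov's inequality finishes the proof.
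\end{proof}

\subsection{Long loops}

Let $\gamma(\rho)$ be the supremum over $x,y\in\Z^d$ of the probability that the LCRW from $x$ visits $y$, and that the set of vertices visited up to and including the first visit to $y$ has diameter at least $\rho$.

\begin{lemma}\label{lem:return}
For $\rho\ge1$, we have $\gamma(\rho)\le C\rho^{-1/8}\eta(\rho)$.
\end{lemma}

\begin{proof}
We may assume that $\rho$ is large. Fix $x$ and $y$, and first require that the walk visits $y$ before leaving a finite set $\Lambda$. Condition on $\cP_{\Lambda\setminus\{y\}}$, and complete it by singletons to a partition of $\Z^d$. By Wilson's algorithm, the probability of the event is at most the probability that, for this partition, $Y_n=y$ and $\diam W_n\ge\rho$ for some $n$.

By \eqref{eq:density} and Lemma~\ref{lem:occupation}, at the cost of a constant factor we may replace $\cP_{\Lambda\setminus\{y\}}\cup\{\{y\}\}$ by $\cP_\Lambda$, restricted to the event that $\{y\}$ is a block. Take a union bound over $n$ and let $\Lambda\uparrow\Z^d$. Lemma~\ref{lem:nash} allows dominated convergence, and we obtain
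\begin{equation}\label{eq:gamma}
\gamma(\rho)\le C\sup_{x,y}\sum_{n\ge0}\P_x\big(Y_n=y,\ \cP(y)=\{y\},\ \diam W_n\ge\rho\big).
\end{equation}
We split the sum at $n_0=\lfloor\rho^{1/4}\rfloor$.

\emph{Terms with $n>n_0$.} The blocks visited during one of the two halves of the time interval have a union of diameter at least $\rho/2$. If it is the first half, apply Lemma~\ref{lem:exit} to that half and Lemma~\ref{lem:nash} to the other. If it is the second half, reverse the path first. These terms therefore contribute at most
\[
C\eta(\rho)\sum_{n>n_0}n^{1-d/2}\le Cn_0^{-1/2}\eta(\rho)\le C\rho^{-1/8}\eta(\rho).
\]

\emph{Terms with $n\le n_0$.} A connected set of diameter at least $\rho$ contains a vertex at distance at least $\rho/5$ from both $x$ and $y$. Let $t$ be the first time at which $\cP(Y_t)$ contains such a vertex. On the event in \eqref{eq:gamma} we have $t\le n$. By Lemma~\ref{lem:exit}, $\P_x(t\le n_0)\le Cn_0\eta(\rho)$.

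The at most $n_0+1$ blocks visited between times $t$ and $n$ form a connected set with at least $\rho/5$ vertices. So one of them has at least $s=\rho/(5n_0+5)\ge c\rho^{3/4}$ vertices. Stop the chain at the first time at or after $t$ when it is in a block of at least this size. That block is not $\{y\}$. By Lemma~\ref{lem:nash}, the expected number of later visits to $y$ is at most
\[
\sum_{j\ge1}\min\{Cj^{-d/2},1/s\}\le Cs^{2/d-1}\le C\rho^{-9/20}.
\]
These terms therefore contribute at most $Cn_0\rho^{-9/20}\eta(\rho)\le C\rho^{-1/5}\eta(\rho)$.
\end{proof}

\subsection{The self-improving bound}

\begin{proof}[Proof of Proposition~\ref{prop:diam}]
Let $\{0\}=A_0\subsetneq A_1\subsetneq\dots\subsetneq A_N=\cP(0)$ be the clusters containing $0$. Condition on $k\le N$ and on $A_0,\dots,A_k$, and write $A=A_k$. By (C2) and (C3), the edge $e(A)$ is uniform on $\partial A$, and the weights of edges with tail outside $A$ keep their original law.

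Run the LCRW from the head of $e(A)$. If it never hits $A$, then $N=k$. By \eqref{eq:cap},
\begin{equation}\label{eq:stop}
\P(N=k\mid A_0,\dots,A_k)\ge\frac{\Capa(A_k)}{2d|A_k|}.
\end{equation}
Otherwise, let $J_k$ be the set of vertices that it visits up to and including its first vertex in $A$. Then $A_{k+1}=A\cup J_k$. A union bound over this last vertex gives
\begin{equation}\label{eq:ear}
\P(N>k,\ \diam J_k\ge\rho\mid A_0,\dots,A_k)\le|A_k|\,\gamma(\rho).
\end{equation}

Fix a large $r$ and put $L=r^{1/200}$. Call a set $A$ \textbf{thin} if $|A|\le r^5$ and $|A\cap(x+\B_j)|\le Lj^2$ for all $x\in A$ and all integers $j\ge1$. By \eqref{eq:size}, $\P(|\cP(0)|>r^5)\le Cr^{-3}$. Since $\cP(0)\subset R(0)$, we can apply \eqref{eq:thin} to each box $x+\B_j$ with $x\in\B_{r^5}$ and $j\le r^5$. This gives
\begin{equation}\label{eq:notthin}
\P(\text{some $A_k$ is not thin})\le Cr^{-3}+Cr^{5(d+1)}e^{-cL}\le Cr^{-3}.
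\end{equation}

Let $g$ be the Green function of $\Z^d$, so that $g(x,y)\le C(1+\|x-y\|_\infty)^{2-d}$. If $A$ is thin and $x\in A$, then
\[
\sum_{y\in A}g(x,y)\le CL\sum_{i\ge0}2^{i(4-d)}\le CL.
\]
Summing the equilibrium potential of $A$ over $A$, we deduce that $\Capa(A)\ge c|A|/L$.

This bound has two consequences. First, by \eqref{eq:stop},
\begin{equation}\label{eq:N}
\P(N\ge L^2,\text{ all $A_k$ are thin})\le(1-c/L)^{\lfloor L^2\rfloor}\le Cr^{-3}.
\end{equation}
Second, let $Z$ be the size of the largest thin cluster containing $0$. Lemma~\ref{lem:cap} gives $\P(Z\ge s)\le CL/s$. Since $Z\le r^5$, we get $\E Z\le CL\log r$.

Suppose that $\diam\cP(0)\ge r$ and $N<L^2$. Then $\diam J_k\ge\rho:=r/(2L^2)$ for some $k<N$. By \eqref{eq:ear}, the probability that this happens for some $k<L^2$ with $A_k$ thin is at most $(L^2+1)\gamma(\rho)\E Z$. Combine this with \eqref{eq:notthin}, \eqref{eq:N} and Lemma~\ref{lem:return}, and use $\eta(\rho)\le4L^4\eta(r)$:
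\begin{equation}\label{eq:boot}
\P(\diam\cP(0)\ge r)\le Cr^{-3}+CL^{29/4}r^{-1/8}(\log r)\,\eta(r)\le Cr^{-1/12}\eta(r).
\end{equation}
After adjusting $C$, this holds for all $r\ge1$.

Suppose that $\P(\diam\cP(0)\ge r)\le Cr^{-a}$ for some $a\in[0,2)$. Then $\eta(r)\le C'r^{-a}$, so \eqref{eq:boot} gives a tail bound with exponent $a+1/12$. Starting from $a=0$ and iterating finitely many times, we reach an exponent larger than $2$. At that point $\eta(r)\le Cr^{-2}$, and \eqref{eq:boot} gives the first claim.

For the second claim, take $r=\lceil s^{0.49}\rceil$. By the first claim and \eqref{eq:thin},
\[
\P(|\cP(0)|\ge s)\le\P(\diam\cP(0)\ge r)+\P(|R(0)\cap\B_r|\ge s)\le Cs^{-1.02},
\]
which is summable in $s$.
\end{proof}

\section{Scaling limit and dimension}\label{sec:scaling}

Let $Y_0=0$. We extend $(Y_n)$ to negative times by a second copy of the chain, independent of the first given the environment. We also record the edge, if any, that is crossed in each step. Seen from $Y_n$, the environment together with the two-sided path is a stationary ergodic sequence.

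\begin{lemma}\label{lem:clt}
There is $\sigma_0\in(0,\infty)$ such that $(n^{-1/2}Y_{\lfloor nt\rfloor})_{t\ge0}$ converges in law under $\P_0$ to $\sigma_0$ times a standard Brownian motion.
\end{lemma}

\begin{proof}
The chain is a random walk among the stationary ergodic conductances $Q(x,y)$, whose sum at each vertex is $1$. By Proposition~\ref{prop:diam}, $\E\sum_yQ(0,y)|y|^2<\infty$. Under these hypotheses, the invariance principle of Kipnis and Varadhan \cite{KV} and De Masi, Ferrari, Goldstein and Wick \cite{DFGW} gives convergence to a Brownian motion with a finite deterministic covariance matrix.

By the symmetries of the lattice, this matrix is a multiple of the identity. It is nonzero because Lemma~\ref{lem:nash} gives $\limsup_n\P_0(|Y_n|\le\ve\sqrt n)\le C\ve^d$.
\end{proof}

Call $k$ a \textbf{cut time} if no block is visited both at a time $\le k$ and at a time $>k$.

\begin{lemma}\label{lem:cut}
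Almost surely, the cut times have a deterministic positive density.
\end{lemma}

\begin{proof}
For $n\ge1$, Lemma~\ref{lem:nash} and Proposition~\ref{prop:diam} give
\[
\P_0(Y_n\in\cP(0))=\E\big[|\cP(0)|\,Q^n(0,0)\big]\le Cn^{-d/2}.
\]
Since $\sum_nn^{1-d/2}<\infty$, there is $\ell$ such that, with positive probability, the sets of blocks visited by $(Y_j)_{j\le0}$ and by $(Y_j)_{j\ge\ell}$ are disjoint.

On this event take a shortest path $B_0,\dots,B_q$ in $\Z^d/\cP$ from the first set to the second. There are countably many possibilities for this path and for the times at which $B_0$ and $B_q$ are visited. So by the Markov property there is a fixed path $B_0,\dots,B_q$ for which the following has positive probability: these sets are blocks, and two independent walks started from $B_0$ and from $B_q$ avoid each other and avoid $B_1,\dots,B_{q-1}$.

By translation invariance we may assume that $0\in B_0$. The forward walk follows the path $B_0,\dots,B_q$ with positive probability. Hence $0$ is a cut time with positive probability, and the ergodic theorem finishes the proof.
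\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Part (a) and the upper bound in (b) are contained in Theorem~\ref{thm:general}.

\emph{Part (c).} The graph $\Z^d/\cP$ is transient by Rayleigh monotonicity. The components of $F$ are one-ended, so their orientation is determined by the unoriented forest. By Theorem~\ref{thm:usf} and Wilson's algorithm rooted at infinity \cite{BLPS}, we can couple so that the future of $\cP(0)$ in $F$ is the loop erasure of $(\cP(Y_n))_{n\ge0}$.

Every step taken at a cut time survives loop erasure, and the pieces between consecutive cut times are erased separately. So we can erase the loops of the two-sided path piece by piece. After the first nonnegative cut time, the result agrees with the loop erasure of the one-sided path.

Call $k$ \textbf{retained} if the step from time $k$ to time $k+1$ crosses an edge between two blocks and survives the erasure. In that case the erased path enters and leaves the block $\cP(Y_k)$ through two given edges. These edges and the history of the block determine the path that the arborescence takes inside it. Let $\ell_k$ be the number of vertices of this path, and let $\ell_k=0$ if $k$ is not retained.

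The sequence $(\ell_k)$ is stationary and ergodic. It satisfies $\ell_k\le|\cP(Y_k)|$, and $\ell_k\ge1$ at cut times. By Proposition~\ref{prop:diam} and Lemma~\ref{lem:cut}, there is $a\in(0,\infty)$ such that $n^{-1}\sum_{0\le k<n}\ell_k\to a$ almost surely. Hence $\Gamma_j\in\cP(Y_{k(j)})$ for some times $k(j)$ with $k(j)/j\to1/a$ almost surely.

Since the $\delta_k$ are identically distributed and square integrable, $\max_{0\le k\le n}\delta_k=o(\sqrt n)$ almost surely. Lemma~\ref{lem:clt} now gives the convergence, with $\sigma=\sigma_0/\sqrt a$.

The LCRW passes through the same blocks in the same order. In each block it takes one step for each cluster contained in that block, and a block $A$ contains fewer than $2|A|$ clusters. So the same argument applies with $\ell_k$ equal to this number of steps.

\emph{The lower bound in (b).} We may assume that $r$ is large. Let $(Y',R')$ be an independent copy of $(Y,R(0))$, in an independent environment. By Lemma~\ref{lem:indep} and translation invariance,
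\[
\E|T(0)\cap\B_r|=\E\big|(R(0)-R')\cap\B_r\big|,
\]
where $R(0)-R'$ is the set of differences.

Let $n=\lfloor\ve r^2\rfloor$, and let $I$ and $I'$ be the sets of cut times of $Y$ and $Y'$ in $[0,n)$. In the coupling above, $Y_i\in R(0)$ for $i\in I$, and likewise $Y'_{i'}\in R'$ for $i'\in I'$. Put
\[
\nu(z)=|\{(i,i')\in I\times I':Y_i-Y'_{i'}=z\}|,\qquad u(z)=\sum_{k\ge0}\E\,Q^k(0,z).
\]
By Lemma~\ref{lem:nash}, $\|u\|_2\le1+C\sum_{k\ge1}k^{-d/4}<\infty$.

For each $z$, the expected number of pairs $i,j\in[0,n)$ with $Y_i-Y_j=z$ is at most $n(u(z)+u(-z))$. Now $Y_i-Y'_{i'}=Y_j-Y'_{j'}$ is equivalent to $Y_i-Y_j=Y'_{i'}-Y'_{j'}$. So independence gives
\[
\E\|\nu\|_2^2\le4n^2\|u\|_2^2\le Cn^2.
\]

Fix $\ve$ small. By this bound and Lemmas~\ref{lem:clt} and~\ref{lem:cut}, for large $r$ the following three statements hold together with probability at least $1/2$:
\begin{itemize}
\item $\nu$ is supported in $\B_r$;
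\item $\|\nu\|_1=|I||I'|\ge cn^2$;
\item $\|\nu\|_2^2\le Cn^2$.
\end{itemize}
On this event, the Cauchy--Schwarz inequality shows that the support of $\nu$ has at least $\|\nu\|_1^2/\|\nu\|_2^2\ge cn^2\ge cr^4$ points. All of them lie in $(R(0)-R')\cap\B_r$.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{question}
Is the wired MSA connected on $\Z^3$ and on $\Z^4$?
\end{question}

Theorems~\ref{thm:general} and~\ref{thm:usf} apply in these dimensions. So by \cite[Section 9]{BLPS}, the question asks whether two independent random walks on $\Z^d/\cP$ intersect almost surely. We expect that they do. The difficulty is that the sum $\sum_nn^{1-d/2}$ in Lemma~\ref{lem:return} diverges for $d\le4$, so we have no useful upper bound on how much the clusters speed up the walk.

\begin{question}
For $d\ge5$, is $\P(\diam\cP(0)\ge r)$ of order $r^{2-d}$?
\end{question}

This is the order of the probability that simple random walk returns to its starting point after reaching distance $r$.

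\begin{question}
Does Theorem~\ref{thm:lattice} hold for other continuous weight distributions, such as the uniform distribution on $[0,1]$?
\end{question}

Proposition~\ref{prop:ust} uses the memoryless property in an essential way. For other distributions, even the existence of the limit is a conjecture \cite[Conjecture 7.2]{RS}.

\end{document}
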